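# Finite chains of β-models and the rows of Bashicu matrices.

Claude

*Autonomous unpublished manuscript*

### Abstract

We compare the Comprehension axioms of second order number theory with Bashicu's system of ordinal notations, and find that the two hierarchies agree level by level. Write $|T|$ for the proof-theoretic ordinal of $T$, and $o(A)$ for the ordinal denoted by the matrix $A$. Let $C^N_h$ be the matrix with $N$ rows, each equal to $0,1,\dots,h$. Let $n\ge1$.

**Theorem 1.** $|\Pi^1_n\text{-CA}_0|$ *is the order type of the Bashicu matrices with $n+1$ rows.*

Alternatively: $|\Pi^1_n\text{-CA}_0|=o(C^{n+2}_1)$. Each further column accounts for one instance of the next Comprehension axiom:

**Theorem 2.** *Let $T^n_h$ be $\Pi^1_n\text{-CA}_0$ + "the $h$-th $\Sigma^1_{n+1}$-jump of $\varnothing$ exists". Then*
$$|T^n_h|=o(C^{n+2}_{h+1}).$$
*Over $\mathrm{ACA}_0$, the wellfoundedness of $C^{n+2}_{h+1}$ is equivalent to $\Pi^1_1$-reflection for $T^n_h$.*

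(The same ordinal belongs to the theory of a chain of $h$ coded $\beta_{n+1}$-models.)

Hence the four-row matrices are an exact notation system for $\Pi^1_3\text{-CA}_0$. The ordinals of $\Delta^1_3\text{-CA}_0+\mathbf{AQI}$ and $\Delta^1_3\text{-CA}_0+\boldsymbol\Sigma^0_3$-Determinacy lie strictly between $o(C^4_1)$ and $o(C^4_2)$.

# 1 Introduction

Welch's paper [13] on $\Sigma^0_3$-Determinacy and arithmetical quasi-inductive definitions (**AQI**) has two aims. One is to say where in $L$ the winning strategies lie. This has since been settled by Welch [14], with a further characterisation by Hachtman [6]. The other, his reason for studying **AQI**, is to approach an ordinal notation system for $\Pi^1_3\text{-CA}_0$. By analogy with Rathjen's work on $\Pi^1_2\text{-CA}_0$ [10], he expected such a system to come from an analysis of finite chains $L_{\zeta_1}\prec_{\Sigma_2}\dots\prec_{\Sigma_2}L_{\zeta_h}$. We give that analysis, for chains of every length and at every level of Comprehension.

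Ordinal analyses reaching these theories have been put forward by Arai [1] and Towsner [12], by way of collapsing functions. The notations used here are much simpler, and they are not ours. They are the integer matrices of BashicuHyudora, ordered lexicographically, with fundamental sequences given by one copying rule. They are closely related to Carlson's pure patterns of resemblance [3].

One row gives $\varepsilon_0$, and two rows give $|\Pi^1_1\text{-CA}_0|$ (see the account in [7]). The corresponding result for Carlson's patterns of order 2 is in Wilken [15]. Hunter [7] proved that the whole system is wellordered by interpreting the $k$-th row as $\Sigma_k$-elementarity in $L$. For $n+1$ rows that argument uses the strength of $\Pi^1_{n+2}\text{-CA}_0$.

Section 2 gives a different wellordering proof, which needs only $\Pi^1_n\text{-CA}_0$. We read a matrix as a typed term, in which the $k$-th row binds variables of level $k$, and prove termination by a reducibility argument. For two rows this is essentially Buchholz's argument for his hydra game [2]. The higher levels borrow the method of Tait and Girard, and our "good blocks" resemble Girard's ptykes [5].

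Section 3 shows that nothing weaker will do. It runs a proof as a program with continuations, in the spirit of Krivine [8], and stores the intermediate data at the columns of a matrix. The extraction of a rank bound adapts Gentzen's boundedness argument [4].

Section 4 returns to the theories of [13]. We bound the ordinals of **AQI** and of $\Sigma^0_3$-Determinacy there, but we have not identified their exact matrices.

## 1.1 Preliminaries

We follow Simpson [11] for subsystems of second order number theory. The language has symbols for the primitive recursive functions, with their defining equations. $\mathrm{WF}(S)$ says that the tree $S\subseteq{}^{<\omega}\omega$ has no infinite branch.

We take $|T|$ to be the supremum of the heights of the primitive recursive trees $S$ with $T\vdash\mathrm{WF}(S)$. For our theories this is the usual proof-theoretic ordinal, by the Kleene–Brouwer ordering. $\Pi^1_1$-reflection for $T$ says that every such tree is wellfounded.

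A $\beta_k$-*model* is a countable coded $\omega$-model for which $\Sigma^1_k$ formulae, with parameters from the model, are absolute. Throughout, $n\ge1$ and $h\ge0$ are fixed.

**Definition 3.** Let $J(X)$ be the set defined from $X$ by a fixed universal $\Sigma^1_{n+1}$ formula.

(i) $T^n_h$ is $\Pi^1_n\text{-CA}_0$ + "$J(\varnothing),J(J(\varnothing)),\dots,J^h(\varnothing)$ exist".

(ii) $S^n_h$ is $\mathrm{ACA}_0$ + "every set belongs to a $\beta_n$-model" + "there are $\beta_{n+1}$-models $M_1\in\dots\in M_h$".

Thus $T^n_0$ is $\Pi^1_n\text{-CA}_0$, and Theorem 1 will be the case $h=0$ of Theorem 2. Inside $L$, the models in (ii) correspond to a $\Sigma_n$-elementary chain of levels. For $n=2$ these are Welch's chains.

### 1.1.1 On the constructible sets

Let $\mathcal L$ be the class of constructible reals. We use the following facts from [11, VII.4–VII.7], all provable in $\Pi^1_n\text{-CA}_0$.

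- $\mathcal L$ is a $\Sigma^1_2$ class, and $\Sigma^1_2$ formulae are absolute for it.
- In $\mathcal L$ every set is constructible, and every set belongs to a $\beta_n$-model.
- In $\mathcal L$ the relation "$E$ enumerates the $<_L$-predecessors of $Y$" is $\Sigma^1_2$.

**Lemma 4.** *Every $\Pi^1_1$ theorem of $S^n_h$ is a theorem of $T^n_h$.*

**Proof.** Reason in $T^n_h$. By the facts above it suffices to find the chain $M_1\in\dots\in M_h$ inside $\mathcal L$.

Suppose that $X\in\mathcal L$ and that $J(X)$ exists. The relativisation of a $\Sigma^1_{n+1}$ formula to $\mathcal L$ is again $\Sigma^1_{n+1}$. So $Z=J(X)^{\mathcal L}$ exists and is recursive in $J(X)$.

In $\mathcal L$ we have Addison's $\Sigma^1_{n+1}$ uniformisation: choose the $<_L$-least witness to the $\Pi^1_n$ matrix. Its leastness can be read off from any $\beta_n$-model containing it and an enumeration of its predecessors, and being a $\beta_n$-model is $\Pi^1_n$.

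Let $H$ consist of the sets which are, in $\mathcal L$, the unique solution of a $\Sigma^1_{n+1}$ formula with parameter $X$. By uniformisation $H$ is $\Sigma^1_{n+1}$-elementary in $\mathcal L$, and it has a code recursive in $Z$.

Each member of $H$ lies in a level of $L$ that has a code in $H$. Since $H$ is coded, these levels have a supremum $\zeta$, and $H=\mathcal P(\omega)\cap L_\zeta$. So $Z$ is definable over $L_\zeta$. Hence $Z$, and with it the code of $H$, is in $\mathcal L$.

Start with $X=\varnothing$, and repeat with $Z$ in place of $X$. Each round uses one jump and adds one model to the chain. Q.E.D.

## 1.2 Matrices and patterns.

We recall the rule from [7], numbering rows from 1. Every earlier column is a 0-*ancestor* of a column $c$. The $k$-*parent* of $c$ is its last $(k-1)$-ancestor with smaller $k$-th entry. The $k$-*ancestors* of $c$ are obtained by iterating this.

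Let $t$ be the last column of $A$. If $t$ has no 1-parent, the *expansion* $A[i]$ is $A$ without $t$. Otherwise let $m$ be largest such that $t$ has an $m$-parent $r$, and let $B$ be the block of columns from $r$ up to, but excluding, $t$. Then $A[i]$ consists of the columns before $r$, followed by $B^0,\dots,B^i$. Here $B^j$ is $B$ with $j(t_k-r_k)$ added to the $k$-th entry of each column $b$ such that $k<m$ and $r$ is $b$ or a $k$-ancestor of $b$. Rows of zeros are ignored.

It is easier to work with the ancestor relations. The axioms for these are Carlson's.

**Definition 5.** A *pattern* is a finite initial segment $P$ of $\omega$ with transitive relations ${<_0}\supseteq{<_1}\supseteq\cdots$, almost all empty, such that $<_0$ is the usual order and

(R) if $a<_{k+1}c$ and $a<b<_kc$, then $a<_{k+1}b$.

The $k$-*parent* of a point is its largest $<_k$-predecessor. The *matrix* of $P$ has as $k$-th entry of column $c$ the number $d_k(c)$ of $<_k$-predecessors of $c$. We write $P{\restriction}t$ for the restriction of $P$ to the points below $t$.

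**Definition 6.** Let $t$ be the last point of $P$, and let $r<_lt$ with $l\ge1$. Put $G=[0,r)$, and for $r\le b<t$ put $b^j=b+j(t-r)$. Let $B^j$ be the set of these $b^j$.

The structure $P(r,l,i)$ has domain $G\cup B^0\cup\dots\cup B^i$. Each $G\cup B^j$ is a copy of $P{\restriction}t$, and for $j<j'$
$$a^j<_kb^{j'}\iff k<l,\quad a<_kt,\quad r\le_kb .$$

If $t$ has no 1-parent, put $P[i]=P{\restriction}t$. Otherwise put $P[i]=P(r,m,i)$, where $m$ is largest such that $t$ has an $m$-parent $r$.

**Lemma 7.** *(i) $P(r,l,i)$ is a pattern.*

*(ii) For $j\ge1$, the $k$-parent of $b^j$ is the copy in $G\cup B^j$ of the $k$-parent of $b$, with one exception. For $k<l$, the $k$-parent of $r^j$ is the copy in $B^{j-1}$ of the $k$-parent of $t$.*

*(iii) The matrix of $P[i]$ is the $i$-th expansion of the matrix of $P$.*

**Proof.** By (R) and transitivity:

(1) *for $x<r$ and $k\le l$, we have $x<_kt$ iff $x<_kr$.*

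(i) The only case of transitivity that is not immediate is $x<_ka^j<_kb^{j'}$ with $x\in G$ and $j<j'$. Here $x<_kt$, so $x<_kr\le_kb$ by (1).

For (R), suppose $x<_{k+1}c^{j'}$ and $x<y<_kc^{j'}$, where $x$ and $y$ are not both in $G\cup B^{j'}$.

If $x\in G$, then $y=b^j$ with $j<j'$. So $k<l$, $b<_kt$ and $r\le_kc$. From (R) and (1) we obtain in turn $x<_{k+1}r$, $x<_{k+1}t$ and $x<_{k+1}b$.

Otherwise $x=a^j$ with $j<j'$. So $k+1<l$, $a<_{k+1}t$ and $r\le_{k+1}c$. Write $y=b^{j''}$. If $j''=j$, then $a<b<_kt$, and so $a<_{k+1}b$. If $j''>j$, we need $r\le_{k+1}b$. This follows by (R) from $b<_kt$ when $j''<j'$, and from $b<_kc$ when $j''=j'$.

(ii) This is read off from the definition.

(iii) Let $a$ be the $k$-parent of $c$. By (R), the other $<_k$-predecessors of $c$ are those of $a$, so $d_k(a)=d_k(c)-1$. Also by (R), any $b$ with $a<b<_{k-1}c$ has $d_k(b)\ge d_k(c)$. So the two notions of parent agree.

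By (1), $d_k(b^j)=d_k(b)+j(d_k(t)-d_k(r))$ when $k<m$ and $r\le_kb$. Otherwise $d_k(b^j)=d_k(b)$. Q.E.D.

We now identify patterns with their matrices. Write $Q\prec P$ if $Q$ is reached from a nonempty $P$ by one or more expansions. Call $P$ *wellfounded* if its tree of successive expansions is, and let $o(P)$ be the height of that tree.

Since $P[0]=P{\restriction}t$, every proper initial segment of $P$ is $\prec P$. Moreover $P[i]$ is an initial segment of $P[i+1]$. By induction, the patterns below a wellfounded $P$ are therefore linearly ordered, in type $o(P)$. The order is the lexicographic one [7].

In $C^N_h$ the relations $<_1,\dots,<_N$ all coincide with $<$. We have $C^{N+1}_1[h]=C^N_h$, and the *Bashicu matrices with $N$ rows* are the patterns $\prec C^{N+1}_1$. More generally:

(∗) $C^{n+2}_{h+1}[k]$ has points $0,\dots,h+k$. They form a $<_{n+1}$-chain, and $a<_{n+2}b$ iff $a<b$ and $a<h$.

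## 1.3 Copying at any root.

**Lemma 8.** *Let $t$ be the last point of $P$, and let $r<_lt$ with $l\ge1$. Then $P(r,l,i)\prec P$ for every $i$.*

**Proof.** Let $P[1]=P(r',m,1)$, so that $l\le m$. If $(r',m)=(r,l)$ we are done.

Otherwise let $P'$ consist of the first $t+1$ points of $P[1]$. Then $P'\prec P$, and $P'$ agrees with $P$ below $t$. In $P'$ the $<_k$-predecessors of $t$ are as before for $k<m$, and are those of $r'$ for $k\ge m$.

So $r<_lt$ still holds in $P'$: either $l<m$, or $l=m$ and $r<_lr'$. Also $P'(r,l,i)=P(r,l,i)$. The last column has decreased lexicographically, and its entries are at most $t$. So after finitely many repetitions we reach the first case. Q.E.D.

# 2 Chains of models prove the matrices wellfounded.

**Theorem 9.** *For each $k$, $S^n_h$ proves that $C^{n+2}_{h+1}[k]$ is wellfounded.*

Put $N=n+2$. We work in $S^n_h$, which includes $\Pi^1_1\text{-CA}_0$. The first step is to turn patterns into terms that may have free variables.

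**Definition 10.** Each *variable* has a level in $\{2,\dots,N\}$. A *string* is a sequence $\vec w=(w_2,\dots,w_l)$ of variables, with $w_j$ of level $j$. It is empty if $l=1$. We write $\vec w_{\ge j}$ for its entries of level at least $j$.

A *forest* is a finite, possibly empty, sequence of trees. A *tree* is an expression
$$\vartheta_{\vec w}\,\vec a.F ,$$
where $\vec w$ is a string, $F$ is a forest, and the variables $\vec a=(a_2,\dots,a_N)$ are bound in $F$. If $F$ is empty, the tree is a *leaf*, written $\vartheta_{\vec w}$.

A *block of level $j$* is an expression $z=\lambda x_2\dots x_{j-1}.F$. We write $z(\vec v)$ for the result of substituting $\vec v$ for $\vec x$ in $F$.

A *context* $c$ is a set of variables together with, for each of these variables $v$, a set $W_v$ of blocks of the same level as $v$. The free variables of these blocks must lie in $c$.

Bound variables are renamed as needed. We write $c\subseteq c'$ when an embedding of $c$ into $c'$ is given that preserves the levels and carries each $W_v$ onto the corresponding set. We suppress the embedding.

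A nonempty forest has a last leaf. The notation $E\langle\vartheta_{\vec v}\rangle$ displays it, and $E\langle F'\rangle$ is the result of putting the trees of $F'$ in its place.

**Definition 11.** Let $F$ be a nonempty forest over $c$ with last leaf $\vartheta_{\vec v}$. Its *reducts* are as follows.

(a) If $\vec v$ is empty and the leaf is a root of $F$, delete the leaf.

(b) If $\vec v$ is empty and the leaf has a parent, delete the leaf. Then replace the tree at that parent by any positive number of consecutive copies of itself.

Otherwise write $\vec v=(\vec u,v_j)$.

(c) If $v_j$ is free in $F$, replace the leaf by $z(\vec u)$ for any $z\in W_{v_j}$.

(d) If $v_j$ is bound, it is the variable $a_j$ of a subtree $\vartheta_{\vec w}\,\vec a.E\langle\vartheta_{\vec v}\rangle$. Define blocks of level $j$ by
$$z_0=\lambda\vec x.\varnothing,\qquad z_{i+1}=\lambda\vec x.\ \vartheta_{\vec x,\vec w_{\ge j}}\,\vec a.E\langle z_i(\vec u)\rangle .$$
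Replace the leaf by $z_i(\vec u)$, for any $i$.

We say that $F$ *terminates* if there is no infinite sequence of successive reducts starting from $F$.

Termination is a $\Pi^1_1$ property, and it is unaffected by extending the context. A concatenation of terminating forests terminates, since a step changes only the last nonempty one.

To a pattern $P$ with ${<_{N+1}}=\varnothing$ we associate a closed forest $\tau(P)$. Its nodes are the points of $P$, arranged by $<_1$. The string at a point has as entry of level $k$ the level $k$ variable bound at the $k$-parent of that point, whenever this parent exists.

**Lemma 12.** *$\tau(P[i])$ is a reduct of $\tau(P)$.*

**Proof.** By (R) for $k=0$, the $<_1$-descendants of a point form an interval immediately after it. So the last point $t$ is the last leaf. If $t$ has no 1-parent, we are in case (a).

Otherwise $P[i]=P(r,m,i)$, and the points from $r$ onwards form the subtree at $r$. Apply Lemma 7(ii). If $m=1$, each $r^j$ has the same parents as $r$, which is case (b).

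If $m\ge2$, then $r^{j+1}$ takes the place of $t$ in the $j$-th copy. Its parents of level below $m$ are those that $t$ would have there, and its other parents are those of $r$. This is case (d). Q.E.D.

**Definition 13.** We define two notions by recursion on the level $j$.

- A block $z$ of level $j$ is *good over $c$* if $z(v_2,\dots,v_{j-1})$ terminates whenever $c'\supseteq c$ and $v_2,\dots,v_{j-1}$ are sound in $c'$.
- A variable $v$ of level $j$ is *sound in $c$* if every member of $W_v$ is good over $c$.

A context $D$ is *$m$-saturated* if the following holds for every block $z$ over $D$ of level at most $m$: if $z(\vec v)$ terminates for all sound $\vec v$ in $D$ itself, then $z$ is good over $D$.

By induction on $j$, goodness and soundness at level $j$ are $\Pi^1_{j-1}$. Both persist to extensions of the context.

**Lemma 14.** *Let $2\le m\le N$, let $M$ be a $\beta_{m-1}$-model, and let $c\in M$. Then there is an $m$-saturated $D\supseteq c$ which is arithmetical in $M$.*

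**Proof.** We build $c=c_0\subseteq c_1\subseteq\cdots$, with each context and each embedding in $M$. We arrange that every block of level at most $m$ over any $c_j$ is considered at some stage $i\ge j$.

Suppose $z$ is considered at stage $i$. If $M$ thinks that $z$ is not good over $c_i$, let $c_{i+1}$ be the first extension in $M$ that witnesses this. Otherwise let $c_{i+1}=c_i$. This is an arithmetical recursion on indices in $M$. Let $D$ be the direct limit.

Suppose that $z$ is not good over $D$, and that it was considered at stage $i$. Then it is not good over $c_i$. This is a $\Sigma^1_{m-1}$ fact, so $M$ agrees. Hence $c_{i+1}$ contains $\vec v$ which $M$ thinks are sound, and for which $M$ thinks $z(\vec v)$ does not terminate. $M$ is right on both counts, and both persist to $D$. Q.E.D.

If $D$ is $m$-saturated, then goodness and soundness over $D$, at levels up to $m$, are arithmetical in $D$ and the set of terminating forests over $D$. So $\Pi^1_1$-Comprehension gives us the following context $D^+$. It is $D$ together with new variables $a_2,\dots,a_m$, where $W_{a_j}$ is the set of *all* good blocks of level $j$ over $D$. These new variables are sound.

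**Lemma 15.** *Let $D$ be $m$-saturated, and let $F$ be a terminating forest over $D^+$. Then $\vartheta_{\vec w^0}\,\vec a.F$ terminates over $D$ for every string $\vec w^0$ of sound variables of $D$.*

Here the variables $a_j$ with $j>m$ do not occur in $F$.

**Proof.** Call a string *allowed* if each of its entries is an entry of $\vec w^0$ or a sound variable of $D$ of level at most $m$. We prove the following by induction along the reduction relation below $F$, over $D^+$:

(2) *$\vartheta_{\vec w}\,\vec a.F$ terminates for every allowed $\vec w$.*

The forests satisfying (2) form a set, so the induction is available. Fix an allowed $\vec w$. We show that every reduct of $Y=\vartheta_{\vec w}\,\vec a.F$ terminates.

*Case 1. $F$ is empty.* If $\vec w$ is empty, the only reduct is the empty forest. Otherwise $\vec w=(\vec u,w_l)$, and the reducts are the $z(\vec u)$ with $z\in W_{w_l}$. These terminate, because $w_l$ and the entries of $\vec u$ are sound.

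*Case 2. $F$ is $F'$ followed by a leaf with empty string.* Then $F'$ is a reduct of $F$, so $\vartheta_{\vec w}\,\vec a.F'$ terminates. The reducts of $Y$ are concatenations of copies of this tree.

*Case 3. $F=E\langle\vartheta_{\vec u,a_j}\rangle$.* Let $z_i$ be as in (d), and put $F_i=E\langle z_i(\vec u)\rangle$. The reducts of $Y$ are the trees $\vartheta_{\vec w}\,\vec a.F_i$. Each $z_i$ is a block over $D$, and we claim that $z_i\in W_{a_j}$.

This is clear for $i=0$. If it holds for $i$, then $F_i$ is a reduct of $F$ over $D^+$, by (c). So (2) holds for $F_i$. In particular
$$z_{i+1}(\vec x)=\vartheta_{\vec x,\vec w_{\ge j}}\,\vec a.F_i$$
terminates for all sound $x_2,\dots,x_{j-1}$ in $D$. By saturation $z_{i+1}$ is good. This proves the claim, and also that (2) holds for every $F_i$.

*Case 4. Otherwise.* The step is of type (b) or (d) within $F$, or of type (c) at a variable of $D$. So every reduct of $Y$ is $\vartheta_{\vec w}\,\vec a.F'$ for some reduct $F'$ of $F$ over $D^+$. It terminates by the induction hypothesis. Q.E.D.

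**Proof of Theorem 9.** By (∗), the forest $\tau(C^{n+2}_{h+1}[k])$ is a single tree $Y_0$, where
$$Y_i=\vartheta_{\vec w^i}\,\vec a^i.Y_{i+1}\qquad(i\le h+k)$$
and $Y_{h+k+1}$ is empty. The entries of $\vec w^i$ are bound at earlier points. The variable $a^i_N$ occurs only if $i<h$.

Starting from the empty context, use Lemma 14 to choose
$$D_0\subseteq D_0^+\subseteq D_1\subseteq D_1^+\subseteq\dots\subseteq D_{h+k}^+ ,$$
taking the new variables of $D_i^+$ from $\vec a^i$.

For $i<h$ we make $D_i$ $N$-saturated, using the $\beta_{n+1}$-model $M_{i+1}$. Then $D_i^+$ is arithmetical in the hyperjump of $M_{i+1}$. So it belongs to the next model of the chain, if there is one, since $\beta_2$-models are closed under hyperjump. For $i\ge h$ we make $D_i$ $(N-1)$-saturated, using any $\beta_n$-model that contains the preceding context.

The entries of $\vec w^i$ are sound in $D_i$. Applying Lemma 15 for $i=h+k,\dots,0$ in turn, we see that $Y_i$ terminates over $D_i$. Now apply Lemma 12. Q.E.D. (**Theorem 9**)

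**Remark 16.** This shows where the two levels are saved over [7]. The first row only requires us to concatenate terminating forests. The second requires only the set of terminating forests. It is at the third row that one first quantifies over contexts.

# 3 The matrices bound the provable ordinals.

Put $C=C^{n+2}_{h+1}$. By Theorem 9, $C$ is wellfounded. Fix a nonempty primitive recursive tree $S$.

**Theorem 17.** *If $T^n_h\vdash\mathrm{WF}(S)$, then the height of $S$ is less than $o(C[k])$ for some $k$.*

We first recast the proof of $\mathrm{WF}(S)$ in a calculus with a single logical operation.

**Definition 18.** A *numerical* formula is a quantifier-free formula without set variables. The *prime* formulae are the numerical formulae, $X(x)$ and $U(x)$. Here $X$ is a set variable, $x$ is a number variable, and $U$ is a new predicate.

The other *formulae* have the form $[\vec v:A_1,\dots,A_p]$, where $\vec v$ lists variables of either sort. This is read as $\neg\exists\vec v\,(A_1\wedge\dots\wedge A_p)$. In particular $[\,:A]$ is the negation of $A$.

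Prime formulae have *level* 0. So does $[\vec v:\vec A]$ when $\vec v$ consists of number variables and every $A_i$ is prime. In all other cases the level of $[\vec v:\vec A]$ is one more than the maximum level of the $A_i$.

**Lemma 19.** ($\mathrm{ACA}_0$) *For $k\ge1$, each $\Sigma^1_k$ formula is equivalent to one of the form $\exists\vec v\bigwedge\vec A$, with every $A_i$ of level at most $k$.*

**Proof.** Let $k=1$. For each subformula of the arithmetical matrix, add an existentially quantified set, intended to contain the codes of the tuples that satisfy it.

This intention is expressed by finitely many universally quantified implications. In each, the hypothesis is a conjunction of prime formulae. The conclusion is a possibly empty disjunction of formulae $\exists\vec y\bigwedge\vec B$, with $\vec y$ number variables and $\vec B$ prime. Such an implication has the form $[\vec x:\vec A,[\vec y:\vec B],\dots,[\vec y\,':\vec B']]$, and so has level at most 1.

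A $\Sigma^1_{k+1}$ formula can then be written $\exists Y[\vec v:\vec A]$, with each $A_i$ of level at most $k$. Q.E.D.

An *abstract* is an expression $B=\{x:\exists\vec v\,\vec A\}$, with each $A_i$ of level at most $n+1$. It has *level* $n+1$ if each $A_i$ has level at most $n$, and level $n+2$ otherwise.

A *sequent* is a finite set of variables, formulae of level at most $n+1$, and *definitions* $X\doteq B$. It must contain the free variables of all its members. To derive a sequent is to refute it. Let $I(X)$ be the level 1 formula
$$[\,y,z:X(y),\ z=y+1,\ [\,:X(z)]\,].$$

**Definition 20.** A sequent $\Gamma$ is an axiom in the following cases.

- (Call) $\Gamma$ contains $[\vec v:\vec A]$ and all the formulae $\vec A(\vec w)$, for some variables $\vec w$.
- (Num) No assignment of natural numbers satisfies all the numerical formulae of $\Gamma$.
- (Ind) $\Gamma$ contains $x=0$, $X(x)$, $I(X)$ and $[\,:X(y)]$.

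We may infer $\Gamma$ from the following premises. A variable added to $\Gamma$ in a premise must be new.

- (Cut) $\Gamma,\vec v,\vec A$ and $\Gamma,[\vec v:\vec A]$.
- (Case) $\Gamma,E$ and $\Gamma,\neg E$, for $E$ numerical.
- (Term) $\Gamma,y,\,y=e$, for $e$ a term in the variables of $\Gamma$.
- (Eq) $\Gamma,X(y)$, if $\Gamma$ contains $X(x)$ and $x=y$. Likewise for $U$.
- (Def) $\Gamma,X,\,X\doteq B$, for $B$ of level $n+1$ with free variables in $\Gamma$.
- (Fold) $\Gamma,X(y)$, if $\Gamma$ contains $X\doteq\{x:\exists\vec v\,\vec A\}$ and $\vec A(y,\vec w)$.
- (Unfold) $\Gamma,\vec v,\vec A(y,\vec v)$, if $\Gamma$ contains $X\doteq\{x:\exists\vec v\,\vec A\}$ and $X(y)$.
- (Branch) $\Gamma,y,U(y)$, "$y$ is an immediate successor of $x$ in $S$", if $\Gamma$ contains $U(x)$.

The *weight* $|d|$ of a derivation $d$ is twice the number of its steps other than (Call).

Use Lemma 19 to write $J(\varnothing)$ as an abstract $B_1$, and $J(Z_{i-1})$ as an abstract $B_i$ for $1<i\le h$. Let $\Gamma_0$ consist of the variables $x,Z_1,\dots,Z_h$, the definitions $Z_i\doteq B_i$, and the formulae $x=\langle\,\rangle$ and $U(x)$.

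**Lemma 21.** *If $T^n_h\vdash\mathrm{WF}(S)$, then $\Gamma_0$ is derivable.*

**Proof.** Suppose not. If the conclusion of a rule is underivable, then so is one of its premises. So we can form an increasing sequence of underivable sequents, starting with $\Gamma_0$, in which every applicable rule is eventually applied. Let $\Gamma_\infty$ be the union.

By (Num), (Case) and (Term), the number variables of $\Gamma_\infty$, taken modulo its equations, form a model of all true universal sentences. The numerical formulae true in this model are exactly those in $\Gamma_\infty$. Interpret each set variable $X$ by $\{x:X(x)\in\Gamma_\infty\}$, and $U$ likewise. By (Eq) this is well defined.

By induction, a formula of level at most $n+1$ is true iff it lies in $\Gamma_\infty$. Indeed, if $[\vec v:\vec A]\in\Gamma_\infty$, then by (Call) no instance of $\vec A$ is contained in $\Gamma_\infty$. If $[\vec v:\vec A]\notin\Gamma_\infty$, then by (Cut) some instance is.

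By (Fold) and (Unfold), all the definitions in $\Gamma_\infty$ are true. So by (Def) every abstract of level $n+1$ defines a set. In particular the sets include those defined by numerical formulae, and are closed under Boolean operations, substitution of terms and projection. With (Ind), this gives $\mathrm{ACA}_0$.

Lemma 19 now gives $\Sigma^1_n$-Comprehension, and shows that $Z_i=J^i(\varnothing)$. So we have a model of $T^n_h$. In it $U$ defines a set which contains the root of $S$, and which by (Branch) contains an immediate successor of each of its members. Hence $S$ has a branch in the model, a contradiction. Q.E.D.

We next run derivations on patterns. Fix $P_0\prec C$. Suppose that for each $P\preceq P_0$ we are given a set $\mathbf U_P\subseteq S$, such that

(†) if $Q\prec P$, then $\mathbf U_P\subseteq\mathbf U_Q$, and each member of $\mathbf U_P$ has an immediate successor in $\mathbf U_Q$.

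A *name* over $P$ is a pair $(\kappa,B)$. Here $\kappa$ is a point of $P$, called the point of the name. $B$ is an abstract whose free variables have been replaced by numbers and by names with points below $\kappa$. An *instance* of a formula is obtained by replacing its free variables by numbers and names.

**Definition 22.** We define, by recursion on the point $u$, when an instance *holds at $u$* in $P$. All its names must have points below $u$.

(i) A numerical instance holds if it is true. $U(\sigma)$ holds if $\sigma\in\mathbf U_P$.

(ii) Let $X$ be the name $(\kappa,\{x:\exists\vec v\,\vec A\})$. Then $X(p)$ holds if there are numbers and names $\vec c$, the names having points below $\kappa$, such that every $A_i(p,\vec c)$ holds at $\kappa$.

(iii) A non-prime instance $F$ of level $l$ holds at $u$ if there are

- a sequent $\Delta$, and a formula $[\vec v:\vec A]$ with free variables in $\Delta$ and $\vec v$ new,
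- a derivation $d$ of $\Delta,\vec v,\vec A$, and
- a frame $(r_0,\dots,r_w;\theta)$ for $\Delta$,

such that $F=[\vec v:\vec A]\theta$, $\ w\ge|d|$, $\ r_w<u$ and $r_0<_lu$.

Here a *frame* for $\Delta$ consists of a chain $r_0<_{n+1}\dots<_{n+1}r_w$ and an assignment $\theta$ to the variables of $\Delta$. The values of $\theta$ are numbers and names with points below $r_0$. We require that $A\theta$ holds at $r_0$ for each formula $A\in\Delta$. For each definition $X\doteq B$ in $\Delta$, of level $l$, we require that $X\theta=(\kappa,B\theta)$ for some $\kappa<_lr_w$.

A *state* on $P$ consists of a derivation $d$ and a frame for its conclusion with $w\ge|d|$.

An *embedding* is a map that preserves every $<_k$. It acts on names, instances and frames by moving their points.

**Lemma 23.** *Let $Q\preceq P$, and let $g$ embed $P{\restriction}u$ into $Q$.*

*(i) $g$ carries frames lying below $u$ to frames.*

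*(ii) Let $u'\in Q$, and suppose that $y<_ku$ implies $g(y)<_ku'$ for all $k\le l$. If $F$ has level at most $l$ and holds at $u$ in $P$, then $gF$ holds at $u'$ in $Q$.*

**Proof.** By induction on $u$. Apply the inductive hypothesis (ii) at $r_0$, with $g(r_0)$ in the role of $u'$. This gives (i).

For (ii), clause (i) of Definition 22 uses only $\mathbf U_P\subseteq\mathbf U_Q$. Clause (ii) follows from the inductive hypothesis at $\kappa$. In clause (iii) the frame is carried to a frame, and the only conditions mentioning $u$ are $r_w<u$ and $r_0<_ku$ for some $k\le l$. Q.E.D.

We record three consequences.

(3) *If $F$ has level at most $l$, holds at $u$, and $u<_lu'$, then $F$ holds at $u'$.*

(4) *If $(s_0,\dots,s_w;\theta)$ is a frame for $\Gamma$, then so is $(s_i,\dots,s_j;\theta)$ for $i\le j\le w$.*

For the formulae this is (3). For the definitions it is (R), since their levels are at most $n+2$.

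(5) *Let $t$ be the last point of $P$, let $r<_lt$ with $l\ge1$, and put $Q=P(r,l,1)$. Let $\pi$ fix the points below $r$ and send $b$ to $b^1$ for $r\le b<t$. Then $Q\prec P$, and $\pi$ carries frames below $t$ to frames. Every instance of level less than $l$ that holds at $t$ in $P$ holds, unchanged, at $\pi(r)$ in $Q$.*

Here $Q\prec P$ by Lemma 8. For the last assertion, apply Lemma 23(ii) with $g$ the identity. Its hypothesis holds by Definition 6 and (1).

**Lemma 24.** *If $P\preceq P_0$ carries a state, then so does some $Q\prec P$.*

**Proof.** Let the state consist of a derivation $d$ of $\Gamma$ and a frame $(s_0,\dots,s_w;\theta)$. Passing to an initial segment, we may assume that $s_w$ is the last point of $P$. Put $P^-=P{\restriction}s_w$.

We consider the last step of $d$. It is not (Num), since the numerical formulae of $\Gamma\theta$ are true. Unless it is (Call), we have $w\ge2$.

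*(Case), (Term), (Eq), (Branch).* Pass to $P^-$ and the chain $s_0,\dots,s_{w-1}$. For (Case), choose the true alternative. For (Term), give $y$ the value of $e\theta$. For (Eq), the added instance already holds. For (Branch), choose the value of $y$ in $\mathbf U_{P^-}$ by (†). Each time we have a state for a premise.

*(Unfold).* Let $X\theta=(\kappa,B\theta)$, with $B$ of level $l$. Definition 22(ii) provides $\vec c$ such that the required instances hold at $\kappa$. They have level less than $l$, and $\kappa<_ls_0$ by (4). So they hold at $s_0$ by (3). Assign $\vec c$ to $\vec v$ and pass to $P^-$ as before.

*(Def).* Assign the name $(s_0,B\theta)$ to $X$. Since $B$ has level $n+1$, the chain $s_1,\dots,s_{w-1}$ gives a state for the premise on $P^-$.

*(Cut).* Let $d_1$ derive $\Gamma,\vec v,\vec A$, and let $d_2$ derive $\Gamma,[\vec v:\vec A]$. Put $p=|d_1|$. The derivation $d_1$ and the frame $(s_0,\dots,s_p;\theta)$ witness that $[\vec v:\vec A]\theta$ holds at $s_{p+1}$. Since $w\ge p+|d_2|+2$, the derivation $d_2$ and the frame $(s_{p+1},\dots,s_{w-1};\theta)$ form a state on $P^-$.

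*(Fold).* Let $X\theta=(\kappa,B\theta)$, with $B$ of level $l$, so that $\kappa<_ls_w$. The instances $\vec A(y,\vec w)\theta$ have level less than $l$, and they hold at $s_w$ by (3). Apply (5) with $r=\kappa$. In $Q$ these same instances hold at $\pi(\kappa)$.

The names in $B\theta$ have points below $\kappa$, so $\pi(X\theta)=(\pi(\kappa),B\theta)$. The unmoved values $\vec w\theta$ have points below $\pi(\kappa)$. They therefore witness Definition 22(ii) for this name at the number $y\theta$. So the image under $\pi$ of $(s_0,\dots,s_{w-1};\theta)$ is a frame for $\Gamma,X(y)$, and we have a state on $Q$.

*(Call).* Here we may assume that $s_0$ is the last point. Let $F=[\vec v:\vec A]\theta$ have level $l$. It holds at $s_0$, and so do the instances $\vec A(\vec w)\theta$. Let $\Delta$, $d'$ and $(r_0,\dots,r_q;\theta')$ witness that $F$ holds. Extend $\theta'$ to $\theta''$ by giving the new variables of $d'$ the values $\vec w\theta$. Under $\theta''$, the formulae which $d'$ adds to $\Delta$ become exactly the instances $\vec A(\vec w)\theta$.

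If $l=0$, these instances are prime and their names are values of $\theta'$. So they hold at $r_0$. Then $d'$ and $(r_0,\dots,r_q;\theta'')$ form a state on $P{\restriction}s_0$.

If $l\ge1$, apply (5) with $r=r_0$. The map $\pi$ fixes the values of $\theta'$. The instances $\vec A(\vec w)\theta$ have level less than $l$, so they hold at $\pi(r_0)$, and the names in $\vec w\theta$ have points below $\pi(r_0)$. So $d'$ and $(\pi(r_0),\dots,\pi(r_q);\theta'')$ form a state on $Q$.

*(Ind).* Write $X$ for $X\theta$, and let $p=y\theta$. Then $X(0)$, $I(X)$ and $[\,:X(p)]$ hold at $s_0$. We may assume that $s_1$ is the last point. Since $n\ge1$ we have $s_0<_2s_1$, so we may put $Q=P(s_0,2,p)\prec P$.

The copies $u_j=s_0^{\,j}$, for $j\le p$, form a $<_1$-chain. By (3), $X(0)$ and $I(X)$ hold at each $u_j$. We claim that $[\,:X(p-j)]$ holds at $u_j$.

For $j=0$ this is given. For $j>0$, take
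$$\Delta=\{X,\ y,\ z,\ z=y+1,\ I(X),\ [\,:X(z)]\}.$$
Assign $p-j$ to $y$ and $p-j+1$ to $z$. With the one-point chain $u_{j-1}$, this is a frame for $\Delta$. The sequent $\Delta,X(y)$ is a (Call) axiom, of weight 0. This proves the claim.

So $X(0)$ and $[\,:X(0)]$ both hold at $u_p$. With one more (Call) axiom we have a state on $Q$. Q.E.D.

**Proof of Theorem 17.** By Lemma 21, let $d$ derive $\Gamma_0$, and put $P_0=C[\,|d|\,]$. Since $T^n_h$ is true, $S$ is wellfounded. Let $\mathbf U_P$ be the set of nodes of $S$ of rank at least $o(P)$. Then (†) holds.

Suppose that the root of $S$ is in $\mathbf U_{P_0}$. Assign the root to $x$, and successively assign to each $Z_i$ the name $(i-1,B_i\theta)$. By (∗), the chain $h,\dots,h+|d|$ then gives a frame for $\Gamma_0$. So $P_0$ carries a state.

By Lemma 24, the patterns $\preceq P_0$ that carry a state have no $\prec$-minimal member. This contradicts Theorem 9. So the height of $S$ is less than $o(P_0)$. Q.E.D. (**Theorem 17**)

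**Proof of Theorems 1 and 2.** We have $o(C)=\sup_ko(C[k])$. Theorem 9, Lemma 4 and Theorem 17 give, in that order,
$$o(C)\le|S^n_h|\le|T^n_h|\le o(C).$$
For $h=0$ this is Theorem 1.

For the equivalence, argue in $\mathrm{ACA}_0$. The $T^n_h$-proofs that $C[k]$ is wellfounded are primitive recursive in $k$. So $\Pi^1_1$-reflection for $T^n_h$ implies that $C$ is wellfounded.

Conversely, suppose that $T^n_h\vdash\mathrm{WF}(S)$ and that $S$ has a branch. The model in Lemma 21 is arithmetically definable, and so is its satisfaction relation for formulae of any fixed complexity. This is enough for that lemma: $T^n_h$ is finitely axiomatisable over its universal axioms, so by cut elimination only formulae of a fixed complexity need occur in the proof of $\mathrm{WF}(S)$. Hence $\Gamma_0$ is derivable.

Let every $\mathbf U_P$ be the set of nodes on the branch. Then (†) holds, and $P_0$ carries a state as above. Carrying a state is arithmetical in the branch, since it asserts the existence of a finite witness. So Lemma 24 yields an infinite descending sequence below $C$. Q.E.D. (**Theorems 1 and 2**)

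**Remark 25.** The impredicativity of Comprehension is confined to the case (Fold). There the witnesses $\vec w$ may be defined from $X$ itself. After copying, they refer to the old name of $X$, while the state continues with a new name that lies above them. The copy must preserve formulae of level $n$, and this is what uses row $n+1$.

**Remark 26.** Hunter [7] records an informal estimate that $C^3_2=(0,0,0)(1,1,1)(2,2,2)$ already accounts for all finite $\Sigma_1$-elementary chains in $L$. Theorem 2 shows that this is too high. That matrix corresponds to a single stable ordinal over $\Pi^1_1\text{-CA}_0$. The finite chains exhaust the three-row matrices.

# 4 AQI and $\Sigma^0_3$-Determinacy need exactly four rows.

We use a standard observation. If $T'$ proves that there is a $\beta$-model of a recursively axiomatised theory $T$, then $|T'|>|T|$. For $T'$ then proves the wellfoundedness of the sum of all the trees that $T$ proves wellfounded.

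**Corollary 27.** *Let $T$ be either $\Delta^1_3\text{-CA}_0+\mathbf{AQI}$ or $\Delta^1_3\text{-CA}_0+\boldsymbol\Sigma^0_3$-Determinacy. Then*
$$|\Delta^1_3\text{-CA}_0|=o(C^4_1)\;<\;|T|\;<\;o(C^4_2)\;<\;\sup_h o(C^4_h)=|\Pi^1_3\text{-CA}_0| .$$

**Proof.** $\Delta^1_3\text{-CA}_0$ is $\Pi^1_4$-conservative over $\Pi^1_2\text{-CA}_0$ [11, IX.4]. So both equalities follow from Theorem 1.

Each choice of $T$ proves that there is a $\beta$-model of $\Delta^1_3\text{-CA}_0$. For **AQI** this is [13, Corollary 12], and for determinacy it is proved in [9].

By [13, Theorems 1 and 30], $T^2_1$ proves that there are $\gamma_0<\gamma_1<\gamma_2$ such that $L_{\gamma_0}\prec_{\Sigma_2}L_{\gamma_1}$ and $L_{\gamma_0}\prec_{\Sigma_1}L_{\gamma_2}$, and such that the reals of $L_{\gamma_0}$ form a $\beta$-model of $\Delta^1_3\text{-CA}_0+\boldsymbol\Sigma^0_3$-Determinacy.

This model also satisfies **AQI**. For on any input in $L_{\gamma_0}$, the pair $(\gamma_0,\gamma_1)$ is a repeat pair, and the existence of such a pair reflects from $L_{\gamma_2}$ to $L_{\gamma_0}$. So $|T|<|T^2_1|=o(C^4_2)$. Q.E.D.

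**Corollary 30.** *For $m\ge1$, let $T$ be $\mathrm{ACA}_0$ with boldface determinacy for the $m$-th level of the difference hierarchy over $\boldsymbol\Sigma^0_3$. Then $|T|$ is denoted by a Bashicu matrix with $m+3$ rows, and by none with fewer.*

**Proof.** Montalbán and Shore [9] show that $T$ proves the existence of a $\beta$-model of $\Delta^1_{m+2}\text{-CA}_0$, and that $\Pi^1_{m+2}\text{-CA}_0$ proves the existence of a $\beta$-model of $T$. So $|\Pi^1_{m+1}\text{-CA}_0|<|T|<|\Pi^1_{m+2}\text{-CA}_0|$. Now apply Theorem 1. Q.E.D.
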